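# Kuramoto's threshold for finitely many oscillators and infinite time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kopell and Strogatz asked whether the order parameter of a large but finite Kuramoto system stays within $O(N^{-1/2})$ of Kuramoto's value for most of the time. We prove this for every coupling below the synchronization threshold, for all initial phases and over infinite time. The rate is optimal in mean square. At the threshold we prove the bound $N^{-1/5}$. Above it, Kuramoto's value bounds the time-averaged coherence of every trajectory up to $O(N^{-1/2})$, and data sampled near the partially locked states realize this value for times $o(N)$. The last result uses the weighted norms and the stability theorem of Dietert, Fernandez and Gérard-Varet.

## 1. The problem and the results

The Kuramoto model with coupling $K>0$ is
$$\dot\theta_j=\omega_j+K\,\mathrm{Im}\big(re^{-i\theta_j}\big),\qquad r=\frac1N\sum_{j=1}^Ne^{i\theta_j}.\tag{1}$$
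Its mean-field version starts from a probability measure $f_0$ on $\mathbb T\times\mathbb R$. This measure is transported by the same equation, with $r(t)=\int e^{i\theta}df_t$. System (1) is the case of an empirical measure. Write
$$\bar r_T=\Big(\frac1T\int_0^T|r(t)|^2dt\Big)^{1/2}.$$

Throughout, $g$ is a bounded probability density on $\mathbb R$, and
$$M=\|g\|_\infty,\qquad K_c=\frac2{\pi M}.$$
We call $g$ *unimodal* if it is even and nonincreasing on $(0,\infty)$. In that case $K_c$ is Kuramoto's threshold. His predicted coherence $r_\infty$ is $0$ for $K<K_c$. For $K>K_c$ it is the positive root of
$$K\Phi(Kr_\infty)=1,\qquad \Phi(R)=\int_{-1}^1g(Rs)\sqrt{1-s^2}\,ds.$$

Strogatz [2, §5] lists two unsolved problems about this prediction. One is stability in the infinite system. The other, which he attributes to Kopell (1986), concerns finite $N$: show that, for most frequencies and initial phases, $|r(t)|$ stays within $O(N^{-1/2})$ of $r_\infty$ for a large fraction of the time. Time averaging is natural here, since even uncoupled oscillators recur to near synchrony.

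### Previous results

* **Infinite system, local results.** Stability of incoherence is proved in [3, 4, 5], and stability of partially locked states in [1, 6].
* **Infinite system, global result.** Dietert [4, Theorem 1] proved $r\in L^2(0,\infty)$ for data of finite energy when $K<2/\int_0^\infty|\hat g|$. For unimodal $g$, this range reaches $K_c$ only if $\hat g\ge0$.
* **Finite $N$, bounded times.** The mean-field approximation holds at each fixed time, with error $O(N^{-1/2})$ [7, 8]. The resulting estimate [1, Corollary 2.2] reaches times of order $\log N$.
* **Finite $N$, infinite time.** There are KAM results for $K$ small depending on $N$ (see [9]), and locking results for strong coupling [10, 11]. The survey [9] records no rigorous result where coupling and heterogeneity balance.
* **Physics.** Formal and numerical work predicts $|r|\sim N^{-1/2}$ below $K_c$ [12, 13], and $|r|\sim N^{-1/5}$ at $K_c$ for random frequencies [14].

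I know of no earlier proof that the infinite-time average of $|r|^2$ tends to zero as $N\to\infty$ at a fixed $K\in(0,K_c)$.

### New results

In Theorems 1 and 2 the frequencies are independent with density $g$. The random variables $Z_N$ and the exceptional events depend on the frequencies, but not on $T$ or the initial phases. The upper bounds therefore hold on every time window of every trajectory.

**Theorem 1 (below threshold).** Let $\varepsilon=1-K/K_c>0$. For all $N$, all $T>0$ and all initial phases,
$$\bar r_T^{\,2}\le\frac{Z_N}N+\frac6{\varepsilon KT},\qquad \mathbb EZ_N\le C\,\frac{\log(e/\varepsilon)}{\varepsilon^2},$$
where $C$ is an absolute constant. Conversely, for every frequency vector and almost all initial phases, $\liminf_{T\to\infty}\bar r_T^{\,2}\ge1/N$.

By Markov's inequality, with probability at least $1-\delta$, every trajectory satisfies $|r(t)|\le AN^{-1/2}$ outside a set of times of upper density at most $C_\varepsilon/(\delta A^2)$. This settles the Kopell–Strogatz problem for all $K<K_c$.

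**Theorem 2 (at and above threshold).** Assume $\int\log(2+|x|)g(x)\,dx<\infty$. Constants depend only on $g$ and $K$.

(a) Let $K=K_c$, and assume $M-g(x)\ge\kappa\min(x^2,1)$ for some $\kappa>0$. For each $A\ge1$, with probability at least $1-CA^{-5/2}$, for all $T$ and all initial phases,
$$\bar r_T\le C\big(AN^{-1/5}+T^{-1/4}\big).$$

(b) Let $g$ be unimodal and $K>K_c$. For all $T$ and all initial phases,
$$\bar r_T\le r_\infty+\frac{Z_N}{\sqrt N}+\frac CT,\qquad\mathbb EZ_N\le C.$$

The next result involves no randomness.

**Theorem 3.** Let $f_0$ be any probability measure, with frequency marginal $\mu$, and put $D=\sup_x|\mu((-\infty,x])-\int_{-\infty}^xg|$. Then
$$\Big(1-\frac K{K_c}\Big)\bar r_T^{\,2}\le2\sqrt D\,\bar r_T+\frac{\log4}{KT}.$$
If $g$ is unimodal, $1-K/K_c$ may be replaced by $1-K\Phi(K\bar r_T)$.

For frequencies at the quantiles $(j-\frac12)/N$ we have $D=1/(2N)$. For $K<K_c$ and almost all initial phases, the limit points of $N\bar r_T^{\,2}$ as $T\to\infty$ then lie in $[1,2\varepsilon^{-2}]$.

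**Corollary 4.** Let $f_0$ be any probability measure with frequency marginal $g$. If $K<K_c$, then
$$\int_0^\infty|r|^2dt\le\frac{\log4}{K(1-K/K_c)},$$
and $f_t$ converges weakly to $g(\omega)\,d\theta\,d\omega/2\pi$. If $g$ is unimodal and $K>K_c$, then $\limsup_T\bar r_T\le r_\infty$.

The stationary states with coherence $r_\infty$ show that both the threshold and the last bound are sharp for unimodal $g$.

Theorem 10 in §7 gives a two-sided result above threshold, for times $o(N)$. **I do not prove the matching lower bound for $K>K_c$ over infinite time.** That part of the problem remains open.

### Method and credit

The key idea of [1] is a one-sided exponential Fourier weight. It amounts to shifting the frequency into one complex half-plane, where transport is dissipative and singular measures become regular. We use this weight in §7. In §§2–6 we apply a similar shift to the response to an arbitrary field, at all depths down to $1/N$. This lets us treat atomic frequency distributions, which [1] excludes.

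The Riccati structure is from [15, 16]. The mass identity in Proposition 5 is the nonlinear Plancherel identity (see [17]). The one-sided derivative bound is a finite-time form of the positivity behind the Thouless formula [18]. Lemma 7 is a comparison of Talenti type (compare [19]), and §5 adapts wavelet thresholding [20]. All these ingredients are proved below.

## 2. Driven oscillators at complex frequency

Let $P_y(x)=y/(\pi(x^2+y^2))$. For a function $v(x,y)$ write $v_y=v(\cdot,y)$. For a measure or density $\nu$ write $\nu_y=P_y*\nu$.

Let $\mathcal V$ be the class of functions $v$, harmonic near the closed upper half-plane, such that
$$0\le v_0\in L^1(\mathbb R),\qquad v_y=P_y*v_0,\qquad a:=-\partial_yv\le1\ \text{ for }y\ge0.$$
The *mass* of $v$ is $m=\int v_0=\int v_y$. The class is preserved by upward shifts and by multiplication by numbers in $[0,1]$.

Fix a continuous field $q:[0,T]\to\mathbb C$ and consider
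$$\dot\theta=\omega-2\,\mathrm{Im}(\bar qe^{i\theta}).\tag{2}$$
Equation (1) is the case $q=Kr/2$. The function $w=e^{i\theta}$ solves
$$\dot w=i\lambda w+q-\bar qw^2\tag{3}$$
with $\lambda=\omega$. For $\lambda=x+iy$ with $y\ge0$, let $z(t,\lambda)$ solve (3) with $z(0)=0$. Set
$$\Lambda(\lambda)=\int_0^T\bar qz\,dt,\qquad v=\frac2T\,\mathrm{Re}\,\Lambda.$$

**Proposition 5.** The function $v$ belongs to $\mathcal V$ and has mass $\frac{2\pi}T\int_0^T|q|^2$. Every solution of (2) satisfies
$$\frac2T\int_0^T\mathrm{Re}(\bar qe^{i\theta})\,dt\le v_0(\omega)+\frac{\log4}T.\tag{4}$$

*Proof. Positivity.* Any solution of (3) satisfies
$$\frac d{dt}(1-|w|^2)=2y|w|^2-2\,\mathrm{Re}(\bar qw)(1-|w|^2).$$
Thus $(1-|w|^2)\exp(2\int_0^t\mathrm{Re}\,\bar qw)$ is nondecreasing, and it is constant if $y=0$. Solutions starting in the closed unit disc stay there. They exist on $[0,T]$ and depend holomorphically on $(\lambda,w(0))$ near the product of the closed half-plane and the closed disc. Also
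$$Tv\ge-\log(1-|z(T)|^2)\ge0,\tag{5}$$
and the first inequality is an equality for $y=0$. As $v$ is bounded and harmonic, $v_y=P_y*v_0$.

*Mass.* Duhamel's formula gives
$$z(t,iy)=\int_0^te^{-y(t-s)}(q-\bar qz^2)\,ds.\tag{6}$$
Hence $|z|\le2\|q\|_\infty/y$, and $yz(t,iy)\to q(t)$ boundedly for $t>0$ as $y\to\infty$. Therefore $\pi y\,v(0,y)\to\frac{2\pi}T\int|q|^2$. By monotone convergence, the same limit equals $\int v_0$.

*Derivative bound.* Take $\omega=x$ real. By the mean value property, the average of $w(t)$ over $w(0)$ on the unit circle is $z(t,x)$. The average of $\theta(T)-\theta(0)$ is therefore $xT-2\,\mathrm{Im}\,\Lambda(x)$. By comparison for the scalar equation (2), this is nondecreasing in $x$. Hence
$$a=\tfrac2T\,\mathrm{Im}\,\Lambda'\le1\quad\text{on the real axis}.$$
The derivative $p=\partial_\lambda z$ solves $\dot p=(i\lambda-2\bar qz)p+iz$ with $p(0)=0$. So $\Lambda'$ is bounded on the half-plane, and the maximum principle gives $a\le1$ throughout.

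*Inequality (4).* At $\lambda=\omega$ we have $\frac d{dt}(w-z)=(w-z)(i\omega-\bar q(w+z))$. Thus
$$|w(T)-z(T)|^2=\exp\Big(-2\int_0^T\mathrm{Re}(\bar qw)\,dt-Tv_0(\omega)\Big).$$
By (5), $|w(T)-z(T)|\ge\frac12(1-|z(T)|^2)=\frac12e^{-Tv_0(\omega)}$. Taking logarithms gives (4). ∎

## 3. Estimates in the class $\mathcal V$

Double integrals are over the upper half-plane unless a region is indicated.

**Lemma 6.** Let $v\in\mathcal V$ have mass $m$. Then:

(i) $v\le\min\big(m/(\pi y),\,2\sqrt{m/\pi}\big)$ and $|a|\le v/y$.

(ii) $\int_{-X}^X|a(x,y)|\,dx\le C(X+\sqrt m)$ for all $X,y>0$.

(iii) For bounded Lipschitz $\chi$,
$$\iint\chi^2|\nabla v|^2\le2\int\chi(x,0)^2v_0\,dx+4\iint v^2|\nabla\chi|^2.$$
In particular $\iint a^2\le2m$.

*Proof.* (i) Use $P_y\le1/(\pi y)$ and $|\partial_yP_y|\le P_y/y$. Since $a\le1$,
$$v(x,y)\le v(x,y+s)+s\le\frac m{\pi s}+s.$$
Take $s=\sqrt{m/\pi}$.

(ii) The function $1-a$ is nonnegative, so
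$$\frac1{2\pi X}\int_{-X}^X(1-a_y)\le\big(P_X*(1-a_y)\big)(0)=1-a(0,X+y)\le1+\frac{2\sqrt{m/\pi}}X.$$
Now use $|a|\le1+(1-a)$.

(iii) For compactly supported $\chi$, Green's formula gives
$$\iint\nabla(\chi^2v)\cdot\nabla v=\int_{y=0}\chi^2va\le\int_{y=0}\chi^2v.$$
Young's inequality for the cross term gives the claim. In general, cut off at radius $L$. The error vanishes as $L\to\infty$, because $L^{-2}\iint_{y<2L}v^2\le2L^{-1}m\sup v$. ∎

The next lemma says that the semicircle is the most concentrated profile of a given mass. This is how Kuramoto's function $\Phi$ enters.

**Lemma 7.** If $g$ is unimodal and $v\in\mathcal V$ has mass $\pi R^2/2$, then $\int gv_0\le R^2\Phi(R)$.

*Proof.* Assume $R>0$. The function $v^*=\mathrm{Re}\sqrt{R^2-\lambda^2}-y$ is the Poisson extension of $\sqrt{(R^2-x^2)_+}$. It has the same mass as $v$, and $-\partial_yv^*=1$ on $(-R,R)\times\{0\}$. Put
$$U(x,y)=\int_{-x}^x(v-v^*)(s,y)\,ds.$$
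The function $U_0$ is odd and continuous, and it vanishes at infinity. We have $U_y=P_y*U_0$, since both sides are odd and have the same derivative. So $U$ is harmonic, tends to zero at infinity, and vanishes on $x=0$. Moreover $U_0(x)\le0$ for $x\ge R$.

Suppose $U$ has a positive maximum in the closed first quadrant. It must be attained at a point $(x_0,0)$ with $0<x_0<R$. Hopf's lemma gives $\partial_yU(x_0,0)<0$. But
$$\partial_yU(x_0,0)=\int_{-x_0}^{x_0}(1-a(s,0))\,ds\ge0,$$
a contradiction.

Hence $\int_{-b}^bv_0\le\int_{-b}^bv^*_0$ for every $b>0$. Write $g=\int1_{(-b,b)}\,\sigma(db)$ almost everywhere, with $\sigma$ a positive measure on $(0,\infty)$. Integrating in $b$ gives $\int gv_0\le\int gv_0^*=R^2\Phi(R)$. ∎

## 4. The main inequality

Consider any solution, with frequency marginal $\mu$. Apply Proposition 5 to its own field $q=Kr/2$, and put
$$c=\frac2{\pi K},\qquad R=K\bar r_T,\qquad\nu=\mu-g\,dx.$$
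Then $m=\pi R^2/2$ and $cm=K\bar r_T^{\,2}$. Integrating (4) against $f_0$ gives
$$cm\le\int v_0\,d\mu+\frac{\log4}T.$$
For every $\ell>0$ we have $v_0\le v_{2\ell}+2\ell$. Therefore
$$\boxed{\ \int(c-g)\,v_{2\ell}\,dx\le\mathcal L(v)+2\ell+\frac{\log4}T,\qquad\mathcal L(v):=\int v_{2\ell}\,d\nu.\ }\tag{7}$$
The left side is at least $(c-M)m=R^2(1/K-1/K_c)$. For unimodal $g$ it is at least $R^2(1/K-\Phi(R))$, by Lemma 7 applied to the shift of $v$.

**Proof of Theorem 3.** Integration by parts gives $|\nu_{2\ell}|\le D\|P_{2\ell}'\|_1=D/(\pi\ell)$. Thus
$$\mathcal L(v)=\int v_0\,\nu_{2\ell}\,dx\le\frac{R^2D}{2\ell}.$$
The infimum of $R^2D/(2\ell)+2\ell$ over $\ell>0$ is $2R\sqrt D$. Insert this in (7) and divide by $K$. ∎

**A property of $\Phi$.** With $\sigma$ as in Lemma 7,
$$\Phi(R)=\int\phi(b/R)\,\sigma(db),\qquad\phi(s)=\int_{-s}^s\sqrt{(1-t^2)_+}\,dt.$$
So $\Phi$ is $C^1$ and nonincreasing on $(0,\infty)$, with $\Phi(0+)=1/K_c$. Its derivative is negative whenever $\sigma((0,R))>0$, that is, whenever $\Phi(R)<1/K_c$. Also $\Phi(R)\le1/R$. For $K>K_c$ the root $r_\infty\in(0,1]$ is therefore unique, and for some $c'>0$,
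$$s^2\big(1-K\Phi(Ks)\big)\ge c'(s-r_\infty)\qquad(r_\infty\le s\le1).\tag{8}$$

**Proof of Corollary 4.** Theorem 3 with $D=0$, together with (8), gives both bounds. It remains to prove weak convergence when $q\in L^2(0,\infty)$.

Perform the construction of §2 on an interval $[s,t]$, and call the resulting function $\Lambda_{s,t}$. By (6) and Young's convolution inequality, $|\Lambda_{s,t}(i)|\le2\int_s^\infty|q|^2$.

Since $\mathrm{Re}\,\Lambda_{s,t}\ge0$, the bounded holomorphic function $H=\Lambda_{s,t}/(1+\Lambda_{s,t})$ satisfies $|H|^2\le\mathrm{Re}\,H$. Hence $\int|H|^2P_1\,dx\le\mathrm{Re}\,H(i)\to0$ as $s,t\to\infty$. It follows that $\Lambda_{s,t}\to0$ in measure with respect to $g\,dx$.

At a real frequency, the time derivative of $\log(1-z\bar w)$ is $-q\bar w-\bar qz$. Consequently
$$\Big|\int_s^t\bar qw\Big|\le|\Lambda_{s,t}|-\log(1-|z(t)|),\qquad|z(t)|^2=1-e^{-2\mathrm{Re}\,\Lambda_{s,t}}.$$
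By (2), $\theta(t)-\omega t$ is Cauchy in $f_0$-measure. Call its limit $\theta_\infty$. For an integer $k\ne0$ and a bounded function $\varphi$,
$$\int e^{ik\theta}\varphi(\omega)\,df_t=\int e^{ik\omega t}e^{ik\theta_\infty}\varphi(\omega)\,df_0+o(1).$$
This tends to zero by the Riemann–Lebesgue lemma, because the frequency marginal is absolutely continuous. ∎

## 5. Proof of Theorem 1

From now on $\mu$ is the empirical measure of the random frequencies, and $\ell=1/N$. We have $-\frac d{dy}v_{2y}=2P_y*a_y$, and $v_y\to0$ uniformly as $y\to\infty$. Hence
$$\mathcal L(v)=2\iint_{y>\ell}a(x,y)\,\nu_y(x)\,dx\,dy.\tag{9}$$
Here $\nu_y(x)$ is the average of the independent centred variables $P_y(x-\omega_j)-g_y(x)$. Using $P_y\le1/(\pi y)$ and $g_y\le M$, we get for $y\ge\ell$
$$\mathbb E\,\nu_y(x)^2\le\frac{g_y(x)}{Ny},\qquad\mathbb E\,\nu_y(x)^4\le\frac{3(M+1)g_y(x)}{(Ny)^2}.\tag{10}$$
The function $v$ depends on the sample. We bound (9) uniformly over $v$, so this dependence does not matter.

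**Upper bound.** Rescale time so that $K=1$. Then $c=2/\pi$, $M<1$, and $\eta:=c-M=\varepsilon c$. Put $y_0=1/(N\eta^2)$ and
$$h(y)=\frac\eta{16}\Big(\frac{y_0}y\Big)^{1/4}1_{y\ge y_0},\qquad Y=\iint_{y>\ell}\nu_y^2\,1_{|\nu_y|>h(y)}.$$

Since $\|a_y\|_1\le m/y$, the region $\{|\nu_y|\le h(y)\}$ contributes to (9) at most
$$2m\int_{y_0}^\infty h(y)\frac{dy}y=\frac{\eta m}2.$$
By Cauchy–Schwarz and Lemma 6(iii), the remaining region contributes at most
$$2\sqrt{2mY}\le\frac{\eta m}4+\frac{8Y}\eta.$$
The left side of (7) is at least $\eta m=\varepsilon\bar r_T^{\,2}$. Thus
$$\bar r_T^{\,2}\le\frac4\varepsilon\Big(\frac{8Y}\eta+\frac2N+\frac{\log4}T\Big).$$

To estimate $\mathbb EY$, use the second moment in (10) below $y_0$ and the fourth moment above it:
$$\mathbb EY\le\int_\ell^{y_0}\frac{dy}{Ny}+\int_{y_0}^\infty\frac{6\,dy}{(Ny)^2h(y)^2}=\frac{2\log(1/\eta)+3072}N.$$
Take $Z_N=\frac4\varepsilon(8NY/\eta+2)$, note that $4\log4<6$, and undo the rescaling.

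**Lower bound.** The divergence of the vector field (1) is
$$-\frac KN\sum_{j\ne k}\cos(\theta_k-\theta_j)=K(1-N|r|^2).$$
The time-$n$ map is a diffeomorphism of $\mathbb T^N$ with Jacobian $J_n=\exp\big(Kn(1-N\bar r_n^{\,2})\big)$. So $J_n$ has mean $1$ for normalized Lebesgue measure. By Markov's inequality and Borel–Cantelli, almost every initial point has $J_n\le n^2$ for all large integers $n$. Hence $\liminf_n\bar r_n^{\,2}\ge1/N$. Since $|r|\le1$, the same holds along real $T$. ∎

## 6. Proof of Theorem 2

Put $Q(v)=\int\min(x^2,1)\,v_0\,dx$. If $Q(v)\le\rho^4$ with $0<\rho\le1$, splitting at $|x|=\rho$ and using Lemma 6(i) gives $m\le4\rho\sqrt{m/\pi}+\rho^2$. Consequently
$$m\le9\rho^2,\qquad v\le\frac{C\rho^2}{\rho+y},\qquad\int v_y^2\,dx\le\frac{C\rho^4}{\rho+y}.\tag{11}$$

**Lemma 8.** Assume the logarithmic moment condition, and let $0<\rho\le1$. There is a random variable $W_\rho\ge0$ with $\mathbb EW_\rho\le C_g\rho^{3/2}N^{-1/2}$ such that
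$$\mathcal L(v)\le W_\rho\max\big(1,Q(v)/\rho^4\big)\qquad\text{for all }v\in\mathcal V.$$

*Proof.* After multiplying $v$ by a number in $(0,1]$, we may assume $Q(v)\le\rho^4$. Let $X(y)=\rho(\rho/y)^{1/8}$. We split (9) into three regions. In each, Hölder's inequality bounds the integral by a quantity depending only on $\nu$. The sum of these quantities is $W_\rho$.

*Region I: $\ell<y<\rho$ and $|x|<X(y)$.* By Lemma 6(i), (ii) and interpolation,
$$\|a_y\|_{L^{4/3}(-X,X)}\le CX^{3/4}(\rho/y)^{1/4}.$$
By (10), $\mathbb E\|\nu_y\|_{L^4(-X,X)}\le CX^{1/4}(Ny)^{-1/2}$. The expected contribution is at most
$$CN^{-1/2}\int_0^\rho\rho^{11/8}y^{-7/8}dy\le C\rho^{3/2}N^{-1/2}.$$

*Region II: the rest of $\ell<y<1$.* Take $\chi=\min(\rho+|x|+y,1)^{3/4}$. Then
$$\chi(x,0)^2\le C\big(\rho^{3/2}+\rho^{-1/2}\min(x^2,1)\big),\qquad|\nabla\chi|^2\le C(\rho+y)^{-1/2}.$$
Lemma 6(iii) and (11) give $\iint\chi^2a^2\le C\rho^{7/2}$. On the other hand, (10) gives
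$$N\,\mathbb E\iint_{\rm II}\chi^{-2}\nu_y^2\le\iint_{\rm II}\big(1+(|x|+y)^{-3/2}\big)g_y(x)\,dx\,\frac{dy}y.\tag{12}$$

For $\rho\le y<1$, the inner integral is at most $1+4My^{-1/2}$. This range contributes at most $C\rho^{-1/2}$.

For $y<\rho$, the inner integral runs over $|x|\ge X=X(y)$. By the tail bound for $P_y$, it is at most
$$4MX^{-1/2}+\int_{|x|>X/2}g+\frac{4y}{\pi X}.$$
Integrate over $0<y<\rho$, using $dy/y=-8\,dX/X$ for the first two terms. The three terms give at most $C\rho^{-1/2}$, $8\int\log_+(2|x|/\rho)g\,dx$ and $C$.

So (12) is at most $C\rho^{-1/2}$. By Cauchy–Schwarz, the expected contribution of region II is at most $C\rho^{7/4}\rho^{-1/4}N^{-1/2}$.

*Region III: $y\ge1$.* Here $\|a_y\|_2\le C\rho^2y^{-3/2}$ and $\mathbb E\|\nu_y\|_2\le(Ny)^{-1/2}$. The expected contribution is at most $C\rho^2N^{-1/2}$. ∎

**Proof of (a).** Now $c=M$. Half of the mass of $P_{2\ell}(x-\cdot)$ lies beyond $x$, on the side away from the origin. Hence $P_{2\ell}*(M-g)\ge\frac\kappa2\min(x^2,1)$, and (7) gives
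$$\frac\kappa2Q(v)\le\mathcal L(v)+\frac2N+\frac{\log4}T.$$
Let $\rho=AN^{-1/5}$. We may assume $\rho\le1$, since otherwise the claim is trivial. By Markov's inequality, $W_\rho\le\kappa\rho^4/4$ with probability at least $1-CA^{-5/2}$. On this event $\mathcal L(v)\le\frac\kappa4(\rho^4+Q(v))$, so
$$Q(v)\le\rho^4+C(N^{-1}+T^{-1}).$$
Finally $m\le C\sqrt{Q(v)}$. This follows from (11) when $Q(v)\le1$, and from $m\le\pi K^2/2$ otherwise. Since $m=\pi K^2\bar r_T^{\,2}/2$, the claim follows.

**Proof of (b).** We have $Q(v)\le m\le\pi K^2/2$, so $\mathcal L(v)\le CW_1$. By (7) and Lemma 7,
$$\bar r_T^{\,2}\big(1-K\Phi(K\bar r_T)\big)\le C(W_1+N^{-1}+T^{-1}).$$
If $\bar r_T\ge r_\infty$, apply (8). This gives the claim with $Z_N=C(\sqrt N\,W_1+1)$. ∎

## 7. Kuramoto's value is attained for times $o(N)$

Let $g$ be unimodal and $K>K_c$. Assume that, for some $\alpha>0$,
$$\int e^{2\alpha\tau}\big(|\hat g|^2+|\hat g'|^2\big)d\tau<\infty.$$
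This includes Gaussian and Cauchy densities. Put $\hat f_n(\tau)=\int e^{-i(n\theta+\tau\omega)}df$, and use the norms of [1]:
$$\|f\|_k^2=\sum_{n\ge1}n^{2k}\int e^{2\alpha\tau}\big(|\hat f_n|^2+|\partial_\tau\hat f_n|^2\big)d\tau.$$
By Sobolev embedding, $r[f]=\int e^{i\theta}df$ satisfies $|r[f]|\le C\|f\|_0$.

Let $\mathrm{dist}(f)$ be the $\|\cdot\|_0$-distance from $f$ to the circle of stable partially locked states. These states have finite norm and coherence $r_\infty$. We use the following published result. There are $\delta_0,C_0,b>0$ such that mean-field solutions with marginal $g$ satisfy
$$\mathrm{dist}(f_0)\le\delta_0\quad\Longrightarrow\quad\mathrm{dist}(f_t)\le C_0e^{-bt}\,\mathrm{dist}(f_0).\tag{13}$$
This is [1, Theorem 2.1], in the uniform form given by §5.1 and Proposition 5.1 there. Its spectral hypothesis is verified in [1, §6.1].

**Lemma 9.** Let $F_0$ have marginal $g$ and $\|F_0\|_0\le B$. Let $F_t$ be its transport by (2), with $q$ continuous and $|q|\le K/2$. Let $G_t$ be the mean-field solution starting from $F_0$. If $|q(s)-\frac K2r[F_s]|\le\eta$ for $s\le t\le L$, then $\|F_t-G_t\|_0\le C_{B,L}\,\eta$.

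*Proof.* Consider the linear system
$$\partial_tU_n=n(\partial_\tau U_n+\bar qU_{n-1}-qU_{n+1})+S_n\quad(n\ge1),\qquad U_0\equiv0.$$
In the energy identity for $\frac12\|U\|_0^2$, the transport term contributes $-\alpha\|U\|_{1/2}^2$. The coupling terms telescope to at most $|q|\|U\|_0^2$. Truncation in $n$ and weak compactness therefore give a solution with
$$\|U(t)\|_0^2+\alpha\int_0^t\|U\|_{1/2}^2\le e^{Kt}\Big(\|U(0)\|_0^2+\frac1\alpha\int_0^t\|S\|_{-1/2}^2\Big).\tag{14}$$

Any uniformly bounded solution with the same data coincides with this one. Indeed, let $H$ be the difference and $h_n=\sup_\tau\min(1,e^{\alpha\tau})|H_n|$. The $h_n$ are uniformly bounded, and Duhamel's formula gives
$$h_n(t)\le\frac{Kn}2\int_0^t(h_{n-1}+h_{n+1}).$$
After $k$ iterations, $h_n(t)\le C(Kt)^k\binom{n+k-1}k$. This tends to zero for $Kt<1$, and we repeat on successive intervals.

Put $p=\frac K2r[G]$. The transform $\hat G$ solves the linear system with field $p$ and the single source $S_1=\bar p\hat g$. So (14) gives $\int_0^L\|G\|_{1/2}^2\le C_{B,L}$.

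The difference $\hat F-\hat G$ solves it with field $q$, zero initial data and source
$$S_n=n\big((\bar q-\bar p)\hat G_{n-1}-(q-p)\hat G_{n+1}\big).$$
Since $|q-p|\le\eta+C\|F-G\|_0$, (14) yields
$$\|F_t-G_t\|_0^2\le C_L\int_0^t\big(\eta^2+\|F-G\|_0^2\big)\big(1+\|G\|_{1/2}^2\big).$$
Gronwall's lemma concludes the proof. ∎

**Theorem 10.** Let $f_0$ be a probability density with marginal $g$ and $\|f_0\|_0<\infty$, whose mean-field solution satisfies $\mathrm{dist}(f_t)\to0$. Start (1) from independent samples of $f_0$, and let $r_N$ be its order parameter. If $t_N\to\infty$ and $t_N\le T_N=o(N)$, then
$$\sup_{t_N\le t\le T_N}\big||r_N(t)|-r_\infty\big|\to0\quad\text{in probability}.$$

By (13), this applies to all densities with marginal $g$ near the circle. Examples are obtained by slightly smoothing a locked state in $\theta$.

*Proof. Step 1: a law of large numbers, uniform over fields.* Let $f_0^N$ be the initial empirical measure. Let $\Theta(\theta_0,\omega)$ be the lifted solution of (2) at a time $t\le T_N$, for any continuous field with $|q|\le K/2$. We claim that
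$$\eta_N:=\sup_{q,t}\Big|\int e^{i\Theta}\,d(f_0^N-f_0)\Big|\to0\quad\text{in probability}.$$

The function $\Theta$ is nondecreasing in both variables. On $[0,2\pi]\times[-\Omega,\Omega]$, its total increment is $2\pi$ in $\theta_0$ and at most $2(\Omega+K)T_N$ in $\omega$.

Divide the first interval into $k$ equal parts and the second into $k\lceil T_N\rceil$. By telescoping, the oscillation of $\Theta$ on a cell, averaged over the cells, is at most $(2\pi+2\Omega+2K)/k$. Truncate this cell oscillation at $2$. Since $f_0$ is absolutely continuous, its $f_0$-integral is at most a number $\beta_\Omega(k)$, independent of $q,t,N$, which tends to zero as $k\to\infty$. Therefore
$$\eta_N\le3\sum_{\text{cells }I}|f_0^N(I)-f_0(I)|+2\beta_\Omega(k)+(f_0^N+f_0)(|\omega|>\Omega).$$
By Cauchy–Schwarz, the sum has expectation at most $k\sqrt{\lceil T_N\rceil/N}$. Let $N\to\infty$, then $k\to\infty$, then $\Omega\to\infty$. This proves the claim.

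*Step 2: iteration.* Let $F_t$ be the transport of $f_0$ by the field $q=Kr_N/2$. By Step 1, $|r_N(t)-r[F_t]|\le\eta_N$ on $[0,T_N]$.

Fix $\delta\in(0,\delta_0]$. Choose $t_0$ with $\mathrm{dist}(f_{t_0})\le\delta/2$, and $L$ with $C_0e^{-bL}\le\frac12$. If $\eta_N$ is small enough, Lemma 9 gives $\mathrm{dist}(F_{t_0})\le\delta$.

Whenever $\mathrm{dist}(F_s)\le\delta$, Lemma 9 and (13) give
$$\mathrm{dist}(F_{s+t})\le C_0e^{-bt}\delta+C\eta_N\qquad(0\le t\le L,\ s+t\le T_N).$$
If $C\eta_N\le\delta/2$, the hypothesis holds again at time $s+L$. By induction, $\mathrm{dist}(F_t)\le(C_0+1)\delta$ on $[t_0,T_N]$. Thus, with probability tending to one, $\big||r_N|-r_\infty\big|\le C\delta$ on that interval, with $C$ independent of $\delta$. Since $\delta$ is arbitrary, the theorem follows. ∎

## References

1. H. Dietert, B. Fernandez, D. Gérard-Varet, *Landau damping to partially locked states in the Kuramoto model*, Comm. Pure Appl. Math. 71 (2018). Numbering follows arXiv:1606.04470, June 2016 version.
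2. S. H. Strogatz, *From Kuramoto to Crawford*, Physica D 143 (2000), 1–20.
3. H. Chiba, *A proof of the Kuramoto conjecture for a bifurcation structure of the infinite-dimensional Kuramoto model*, Ergodic Theory Dynam. Systems 35 (2015).
4. H. Dietert, *Stability and bifurcation for the Kuramoto model*, J. Math. Pures Appl. 105 (2016); arXiv:1411.3752.
5. B. Fernandez, D. Gérard-Varet, G. Giacomin, *Landau damping in the Kuramoto model*, Ann. Henri Poincaré 17 (2016).
6. H. Dietert, *Stability of partially locked states in the Kuramoto model through Landau damping with Sobolev regularity*, arXiv:1707.03475.
7. C. Lancellotti, *On the Vlasov limit for systems of nonlinearly coupled oscillators without noise*, Transport Theory Statist. Phys. 34 (2005).
8. H. Chiba, *Continuous limit of the moments system for the globally coupled phase oscillators*, arXiv:1003.5024.
9. H. Dietert, B. Fernandez, *The mathematics of asymptotic stability in the Kuramoto model*, Proc. R. Soc. A 474 (2018); arXiv:1801.01309.
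10. S.-Y. Ha, S. W. Ryoo, *Asymptotic phase-locking dynamics and critical coupling strength for the Kuramoto model*, arXiv:2004.05252.
11. J. C. Bronski, L. Wang, *Partially phase-locked solutions to the Kuramoto model*, arXiv:2007.05485.
12. H. Daido, *Intrinsic fluctuations and a phase transition in a class of large populations of interacting oscillators*, J. Stat. Phys. 60 (1990).
13. M. A. Buice, C. C. Chow, *Correlations, fluctuations and stability of a finite-size network of coupled oscillators*, arXiv:0704.1650.
14. H. Hong, H. Chaté, H. Park, L.-H. Tang, *Entrainment transition in populations of random frequency oscillators*, Phys. Rev. Lett. 99 (2007).
15. E. Ott, T. M. Antonsen, *Low dimensional behavior of large systems of globally coupled oscillators*, Chaos 18 (2008).
16. S. A. Marvel, R. E. Mirollo, S. H. Strogatz, *Identical phase oscillators with global sinusoidal coupling evolve by Möbius group action*, Chaos 19 (2009).
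17. T. Tao, C. Thiele, *Nonlinear Fourier analysis*, arXiv:1201.5129.
18. W. Craig, B. Simon, *Subharmonicity of the Lyaponov index*, Duke Math. J. 50 (1983).
19. G. Di Blasio, B. Volzone, *Comparison and regularity results for the fractional Laplacian via symmetrization methods*, J. Differential Equations 253 (2012).
20. D. L. Donoho, I. M. Johnstone, *Ideal spatial adaptation by wavelet shrinkage*, Biometrika 81 (1994).
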